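\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}
\title{\bf Monokinetic mean-field limit for charges coupled to the Maxwell equations, down to the classical electron radius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ rigid charges of radius $r$ that interact through their own Maxwell field, in the mean-field scaling and with nearly monokinetic data. Bounded energy forces $r\gtrsim 1/N$. We prove the mean-field limit for all such radii tending to zero, for as long as the limit flow is smooth. If $Nr\to\infty$, the limit is the relativistic pressureless Euler-Maxwell system, that is, the monokinetic Vlasov-Maxwell system. If $Nr$ has a finite positive limit, the self-fields survive, and Abraham's electromagnetic momentum is added to the mechanical momentum of the fluid. In that case the mean square error is $O(N^{-2/3})$ for natural random data. The proof rests on a relative energy that contains the Poynting momentum of the perturbation.
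\end{abstract}

\tableofcontents

\section{Introduction}

\noindent An electron beam can be described either by its particles or by continuum equations, and a basic problem of kinetic theory is to deduce the second description from the first. A point charge has infinite field energy, so the particles must be given a size. We use the rigid charges of Abraham \cite{Ab,Sp}. Fix $m>0$ and a radial function $\varphi\ge0$ in $C_c^\infty(\{|x|<1\})$ with $\int\varphi=1$. For $0<r\le1$ put $\varphi_r=r^{-3}\varphi(\cdot/r)$. In units where light has speed one, $N$ particles of charge $1/N$, bare mass $m/N$ and radius $r$ in $\R^3$ obey
\begin{equation}\label{micro}
\left\{
\begin{aligned}
&\dot q_i=v_i,\qquad \frac{d}{dt}p(v_i)=\int\varphi_i\,(E_N+v_i\times B_N)\,dx,\\
&\partial_tE_N=\curl B_N-J_N,\qquad \partial_tB_N=-\curl E_N,\\
&\dv E_N=\rho_N,\qquad \dv B_N=0.
\end{aligned}\right.
\end{equation}
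Here $p(v)=m\gamma(v)v$, $\gamma(v)=(1-|v|^2)^{-1/2}$, and
\[
\varphi_i=\varphi_r(\cdot-q_i),\qquad \rho_N=\frac1N\sum_i\varphi_i,\qquad J_N=\frac1N\sum_iv_i\varphi_i .
\]
Each particle feels the whole field, its own included. The problem is to find the limit as $N\to\infty$ and $r\to0$.

The energy sets the smallest admissible radius. Keeping only the gradient part of $E_N$, and dropping the positive interactions between different particles, we get
\begin{equation}\label{kappaN}
\frac12\int|E_N|^2dx\ \ge\ \kappa_N:=\frac{e_0}{Nr},\qquad e_0:=\iint\frac{\varphi(x)\varphi(y)}{8\pi|x-y|}\,dx\,dy .
\end{equation}
Thus bounded energy requires $r\gtrsim1/N$, which is the classical electron radius in these units. The endpoint is the physical case. Indeed, if lengths and times are multiplied by $N$ and fields are divided by $N$, then \eqref{micro} describes particles of charge $1$, bare mass $m$ and radius $Nr$. So when $Nr$ is constant, the microscopic laws do not depend on $N$ at all.

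The available results stay far from this scale. For fixed $r$, Golse \cite{Go} derived a regularized Vlasov-Maxwell system, after Elskens-Kiessling-Ricci \cite{EKR} had treated a scalar wave field. Lazarovici \cite{La} reached the Vlasov-Maxwell system itself, for regular distribution functions, with $r\ge N^{-\delta}$ and $\delta<1/12$. Self-interaction is negligible in these works. Its effect on the inertia was analysed by Kunze-Spohn for one charge in slowly varying external fields \cite{KS1} and for a fixed number of slow, distant charges \cite{KS2}. Much more is known for instantaneous Coulomb forces. There Lazarovici-Pickl \cite{LP} allowed a cut-off of almost $N^{-1/3}$, and Duerinckx-Serfaty \cite[Appendix]{Se} removed the cut-off for \emph{monokinetic} data, in which the velocity of a particle is close to a function of its position. We know of no counterpart of the latter theorem for the Maxwell equations.

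This paper proves such a counterpart, in the whole range permitted by \eqref{kappaN}. If $\kappa_N\to\kappa\in[0,\infty)$, the limit of \eqref{micro} is
\begin{equation}\label{macro}
\left\{
\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,\qquad (\partial_t+u\cdot\nabla)P_\kappa(u)=E+u\times B,\\
&\partial_tE=\curl B-\rho u,\qquad \partial_tB=-\curl E,\\
&\dv E=\rho,\qquad\dv B=0,
\end{aligned}\right.
\end{equation}
where
\begin{equation}\label{Pg}
P_\kappa=p-\kappa\nabla g,\qquad
g(w)=(1-|w|^2)\frac{\operatorname{artanh}|w|}{|w|}=1-\sum_{n\ge1}\frac{2|w|^{2n}}{4n^2-1}.
\end{equation}
For $\kappa=0$, the measure $\rho(t,x)\delta_{v=u(t,x)}$ solves the relativistic Vlasov-Maxwell system. The additional term $-\kappa\nabla g(w)=\frac43\kappa w+O(|w|^3)$ is Abraham's electromagnetic momentum.

The starting point of the proof is a device used by Yao-Zhu \cite{YZ} for the one-dimensional Navier-Stokes-Maxwell equations. In their problem the work of the Lorentz force cannot be estimated by itself. They test Amp\`ere's law with the product $\hat ub$ of the background velocity and the magnetic field. This adds $\varepsilon E\hat ub$ to the energy and merges the bad term with the Ohmic one. The three-dimensional form of their energy density is
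\begin{equation}\label{W}
W_{\hat u}(E,B)=\tfrac12|E|^2+\tfrac12|B|^2-\hat u\cdot(E\times B),
\end{equation}
which is positive definite for $|\hat u|<1$. We apply it to the difference of the microscopic and macroscopic fields. The work of the singular microscopic force then cancels. Related modulated energies have been used for continuum models, in quasineutral limits \cite{BMP,PS} and in semiclassical limits \cite{Sa,BP}. For a single particle and constant $\hat u$, energy minus $\hat u$ times momentum is the usual Lyapunov functional \cite{BG,IKM}.

When $r\sim1/N$, the difference of the fields does not tend to zero in $L^2$, and three more difficulties arise.

First, the self-energies must be subtracted without losing positivity. We screen each charge on an ellipsoid adapted to the local velocity. This is an anisotropic form of the smearing method for Coulomb gases, see \cite{Se}. It also controls the close pairs.

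Secondly, the derivative of the energy contains $\nabla\hat u$ multiplied by the Maxwell stress, and the stress of the self-fields is of order one. We therefore do not take $\hat u=u$. We flatten $u$ around each particle, on a ball whose size is set by the nearest neighbour. Radii of this kind are used in \cite{Se}, and test fields that are constant near singularities are familiar from vortex dynamics \cite{Je}.

Thirdly, a term linear in the perturbation remains, because the momentum stored near a particle does not adjust instantly to its velocity. We show that, up to quadratic errors, this term is the time derivative of a small quantity. The construction is suggested by the symplectic projection in soliton perturbation theory. It needs no decay of radiation near the particles. Hence we impose no smallness on $\kappa/m$ and no condition on the zeros of $\widehat\varphi$.

The appendix contains the computation of the field of a moving charge and the solvability of \eqref{micro} and \eqref{macro}.

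\vspace{2mm}
\textbf{Notations:} Integrals without a domain are over $\R^3$, and $\|\cdot\|$ is the $L^2(\R^3)$ norm. We write $F_N=(E_N,B_N)$ and $F=(E,B)$, and $X=(X^E,X^B)$ for any other $\R^6$-valued field. We set
\[
\cA X=(\curl X^B,-\curl X^E),\qquad \Sigma_wX=(X^E+w\times X^B,\ X^B-w\times X^E).
\]
The operator $\cA$ is skew-adjoint, the matrix $\Sigma_w$ is symmetric, and $W_w(X)=\frac12\Sigma_wX\cdot X\ge\frac12(1-|w|)|X|^2$. Positive constants $c,C$, and those implied by $O(\cdot)$, may depend on $m,\varphi,\kappa,T$ and the solution of \eqref{macro}. They never depend on $N$, $r$ or the solution of \eqref{micro}.

\section{Preliminaries and main results}

\subsection{Uniformly moving charge}

\noindent For $|w|<1$, the operator $-\Delta_w=-\Delta+(w\cdot\nabla)^2$ has the fundamental solution
\[
K_w(x)=\frac1{4\pi|x|_w},\qquad |x|_w^2=(1-|w|^2)|x|^2+(w\cdot x)^2 .
\]
Note that $\sqrt{1-|w|^2}\,|x|\le|x|_w\le|x|$. For a scalar function $\psi$ let
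\[
\mathcal F_w\psi=\big(-\nabla\psi+w\,(w\cdot\nabla\psi),\ -w\times\nabla\psi\big).
\]
Direct computation gives
\begin{equation}\label{Fw}
\dv(\mathcal F_w\psi)^E=-\Delta_w\psi,\quad \dv(\mathcal F_w\psi)^B=0,\quad
\Sigma_w\mathcal F_w\psi=\big(-(1-|w|^2)\nabla\psi,\,0\big).
\end{equation}
The field of a unit charge of radius $r$ moving with velocity $w$ is
\[
S_w=\mathcal F_w\phi_w,\qquad \phi_w=K_w*\varphi_r .
\]
We also write $\Phi_w=(1-|w|^2)\phi_w$.

Say that a function is \emph{of order $k$}, for $k=1,2$, if it equals $H_w*\varphi_r$, where $H_w(x)$ is independent of $r$, homogeneous of degree $-k$ in $x$, and smooth on $\{x\ne0,\ |w|<1\}$. Derivatives in $w$ preserve the order, and an $x$-derivative turns order $1$ into order $2$. Thus $\phi_w,\Phi_w$ are of order $1$ and $S_w$ is of order $2$.

\begin{lemma}\label{soliton}
A function of order $k$ is bounded by $C_\beta(r+|x|)^{-k}$ for $|w|\le\beta<1$. Moreover,
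\begin{gather}
(w\cdot\nabla+\cA)S_w=(w\varphi_r,0),\label{travel}\\
\frac12\int\Phi_w\varphi_r=\frac{e_0}{r}\,g(w),\qquad \int S_w^E\times S_w^B=-\frac{e_0}{r}\,\nabla g(w).\label{self}
\end{gather}
\end{lemma}

\subsection{The limit flow}

\noindent The series in \eqref{Pg} shows that $-\nabla^2g\ge\frac43I$. Hence the symmetric matrix $DP_\kappa$ satisfies $DP_\kappa\ge Dp\ge mI$.

We call a solution of \eqref{macro} on $[0,T]\times\R^3$ \emph{regular} if $u$ and $F$ are $C^1$ and bounded together with their first derivatives, $F\in C([0,T];L^2)$, each $\rho(t)$ is a probability density, and
\[
\beta:=\sup|u|<1 .
\]
Then $\rho=\dv E$ is bounded in $L^1\cap L^\infty$.

\begin{lemma}\label{exist}
{\rm(i)} For data with $|v_i(0)|<1$ and $F_N(0)\in L^2$ that satisfy the divergence constraints, \eqref{micro} has a unique global solution with $q_i,v_i\in C^1$ and $F_N\in C(\R;L^2)$.

{\rm(ii)} Let $\kappa\ge0$ and $(u_0,E_0,B_0)\in H^3$. Suppose that $\sup|u_0|<1$, $\dv B_0=0$, and $\rho_0=\dv E_0$ is a probability density. Then \eqref{macro} has a regular solution with these data for some $T>0$.
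\end{lemma}

Lemmas \ref{soliton} and \ref{exist} are proved in the appendix. Below, a solution of \eqref{micro} is always one given by (i). To compare it with a regular solution, put
\[
\lambda=\max\{r,N^{-1/3}\},\qquad u_i=u(t,q_i(t)),\qquad \cK(t)=\frac1N\sum_i\gamma(v_i)|v_i-u_i|^2 .
\]
Our first result concerns the range $1/N\ll r\ll1$.

\begin{theorem}\label{thm1}
Let $(\rho,u,F)$ be a regular solution of \eqref{macro} on $[0,T]$ with $\kappa=0$. There are $\lambda_0,C>0$ such that, if $\lambda\le\lambda_0$ and $\kappa_N\le1$, every solution of \eqref{micro} satisfies
\[
\sup_{[0,T]}\big(\cK+\|F_N-F\|^2\big)\le C\Big(\cK(0)+\|(F_N-F)(0)\|^2+r^2+\frac1{Nr}\Big).
\]
\end{theorem}

\subsection{Superposition of the limit flow and the self-fields}

\noindent To reach $r\sim1/N$, we compare $F_N$ with the sum of $F$ and the near fields of the particles. Let $S_i=S_{u_i}(\cdot-q_i)$ and $d_{ij}=|q_i-q_j|$, and define
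\begin{gather*}
G=F_N-F-\frac1N\sum_i\mathbf 1_{\{|x-q_i|<\lambda\}}S_i,\qquad
\cI=\frac1{N^2}\sum_{i\ne j,\ d_{ij}\le\lambda}\frac1{r+d_{ij}},\\
\cD=\cK+\|G\|^2+\cI .
\end{gather*}
The term $\cI$ measures the interaction energy of the close pairs. The main result is the following.

\begin{theorem}\label{thm2}
Let $\kappa\ge0$, and let $(\rho,u,F)$ be a regular solution of \eqref{macro} on $[0,T]$. There are $\lambda_0,C>0$ such that, if $\lambda\le\lambda_0$ and $|\kappa_N-\kappa|\le1$, every solution of \eqref{micro} satisfies
\begin{equation}\label{main}
\sup_{[0,T]}\cD\le C\epsilon_N^2,\qquad \epsilon_N^2:=\cD(0)+N^{-2/3}+r^2+|\kappa_N-\kappa|^2 .
\end{equation}
Consequently, for $t\in[0,T]$ and $\Theta\in C_c^1(\R^6)$,
\begin{equation}\label{conv}
\|F_N-F\|_{L^1+L^2}\le C\epsilon_N,\qquad
\Big|\frac1N\sum_i\Theta(q_i,v_i)-\int\Theta(x,u)\rho\,dx\Big|\le C_\Theta\,\epsilon_N .
\end{equation}
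\end{theorem}

No lower bound on the distances $d_{ij}$ is assumed, so the charges may overlap. Individual speeds may be arbitrarily close to $1$. The quantity $\cD(0)$ is small for independent particles that carry their own fields.

\begin{theorem}\label{thm3}
In Theorem \ref{thm2}, assume also that $F(0)\in H^1$. Let the $q_i(0)$ be independent with density $\rho(0)$, and at $t=0$ take
\[
v_i=u(0,q_i),\qquad F_N=\frac1N\sum_iS_i+F^{\rm in},\qquad F^{\rm in}:=\varphi_r*F(0)-\mathbb E S_1 .
\]
The field $F^{\rm in}$ is deterministic and divergence free, and
\[
\mathbb E\,\epsilon_N^2\le C\big(N^{-2/3}+r^2+|\kappa_N-\kappa|^2\big).
\]
In particular, $\mathbb E\,\epsilon_N^2\le CN^{-2/3}$ if $\kappa>0$ and $r=e_0/(\kappa N)$.
\end{theorem}

\begin{remark}
The condition $Nr\to\infty$ is sharp for the validity of the usual Vlasov-Maxwell system. Let $\kappa>0$, and take data as in Lemma \ref{exist}(ii) with $\rho_0(E_0+u_0\times B_0)\not\equiv0$. The limit given by Theorem \ref{thm3} satisfies
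\[
(\partial_t+u\cdot\nabla)p(u)-(E+u\times B)=\kappa\nabla^2g(u)\,DP_\kappa(u)^{-1}(E+u\times B),
\]
and the right side is nonzero on an open set where $\rho>0$. Nor is $P_\kappa$ the relativistic momentum for another mass: $-\nabla g=(\frac43+\frac8{15}|w|^2+\cdots)w$ is not a multiple of $\gamma(w)w=(1+\frac12|w|^2+\cdots)w$.
\end{remark}

\begin{remark}
As in \cite{Se}, the monokinetic assumption is essential to the method. We prove nothing for distribution functions with a velocity spread of order one, or after the limit flow has become singular.
\end{remark}

\section{Proofs of the theorems}

\noindent We work under the assumptions of Theorem \ref{thm2}. The other two theorems are deduced at the end. We often use
\begin{equation}\label{scales}
r\le\lambda\le1,\qquad \frac1{N\lambda}\le\lambda^2,\qquad \frac1{Nr}\le C .
\end{equation}
The differences $F'=(E',B')=F_N-F$, $\rho'=\rho_N-\rho$ and $J'=J_N-\rho u$ satisfy
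\begin{equation}\label{pert}
\partial_tF'=\cA F'-(J',0),\qquad \dv E'=\rho',\qquad\dv B'=0 .
\end{equation}
The acceleration $a=\partial_tu+u\cdot\nabla u$ equals $DP_\kappa(u)^{-1}(E+u\times B)$. So it is $C^1$ and bounded together with its first derivatives. With $a_i=a(t,q_i)$ and $\delta_i=v_i-u_i$, we have
\begin{equation}\label{udot}
\dot u_i=a_i+O(|\delta_i|),\qquad |\delta_i|+|\dot u_i|+|a_i|+|\dot a_i|\le C .
\end{equation}

Fix a smooth function $0\le\chi\le1$ that equals $1$ on $\{|x|\le1\}$ and is supported in $\{|x|<2\}$. Let
\[
\ell_i=\min\Big\{\lambda,\ \frac14\min_{j\ne i}d_{ij}\Big\},\qquad \Omega_i=\{x:|x-q_i|<\ell_i\}.
\]
The flattened velocity is
\begin{equation}\label{uhat}
\hat u=u+\sum_i\chi\Big(\frac{x-q_i}{\ell_i}\Big)(u_i-u),
\end{equation}
where a term with $\ell_i=0$ is taken to be zero. Our relative energy is
\begin{equation}\label{H}
\cH=\frac1N\sum_i\Big[m\gamma(v_i)-u_i\cdot p(v_i)-m\sqrt{1-|u_i|^2}-\kappa_Ng(u_i)\Big]+\int W_{\hat u}(F').
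\end{equation}
Finally, put $\cQ=\cD+\lambda^2$.

\begin{proposition}[A priori estimates]\label{prop}
If $\lambda_0$ is small, then $\cH$ is Lipschitz on $[0,T]$, and there is a $C^1$ function $\cC(t)$ such that
\begin{gather}
c\cQ-C\lambda^2\le\cH\le C\cQ,\label{coer}\\
|\cC|\le C(\lambda\cQ+\lambda^2),\label{Csmall}\\
\Big|\frac d{dt}(\cH+\cC)\Big|\le C\big(\cQ+|\kappa_N-\kappa|^2\big)\quad\text{for a.e. }t.\label{gron}
\end{gather}
\end{proposition}

We prepare the proof with two lemmas on the geometry of the configuration.

\begin{lemma}\label{mult}
The field $\hat u$ is Lipschitz in $(t,x)$ and equals $u_i$ on $\Omega_i$. It satisfies
\[
|\hat u|\le\beta,\qquad|\nabla_{t,x}\hat u|\le C,\qquad|\hat u-u|\le C\lambda,\qquad|\hat u-u_i|\le C|x-q_i| .
\]
\end{lemma}

\begin{proof}
Since $2\ell_i+2\ell_j\le d_{ij}$, the balls $\{|x-q_i|<2\ell_i\}$ are disjoint. On the $i$-th ball, $\hat u$ is a convex combination of $u$ and $u_i$, and $|u_i-u|\le C\ell_i$. In particular each term of \eqref{uhat} is continuous, also at times when $\ell_i=0$.

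The functions $q_i$ and $\ell_i$ are $1$-Lipschitz in $t$. So, when $\ell_i>0$, the first derivatives of the cut-off are $O(1/\ell_i)$, and those of the $i$-th term are $O(1)$. Each term is therefore Lipschitz, and disjointness gives the uniform bound on $\nabla_{t,x}\hat u$. Finally, $q_i$ lies in no ball with index $j\ne i$. Hence $\hat u(t,q_i)=u_i$, which gives the last bound.
\end{proof}

Let $L=5/\sqrt{1-\beta^2}$ and introduce the majorants
\[
h_i=\frac{\mathbf 1_{\{|x-q_i|\le L\lambda\}}}{(r+|x-q_i|)^2},\quad
h_i^*=h_i\mathbf 1_{\R^3\setminus\Omega_i},\quad k_i=(r+|x-q_i|)h_i,\quad M=|G|+\frac1N\sum_jh_j .
\]
By Lemma \ref{soliton}, $|F'|\le CM$. Also $\int h_i\le C\lambda$ and $\int k_i\le C\lambda^2$.

\begin{lemma}\label{pairs}
At every time,
\begin{gather}
\frac1{N^2}\sum_{i\ne j}\int(h_ih_j+k_i\varphi_j)+\frac1{N^2}\sum_i\frac1{r+\ell_i}
+\Big\|\frac1N\sum_ih_i^*\Big\|^2\le C(\cI+\lambda^2),\label{p1}\\
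\frac1N\sum_i\int h_i^*M\le C\cQ,\qquad
\frac1N\sum_i\int k_iM\le C(\lambda\cQ+\lambda^2).\label{p2}
\end{gather}
\end{lemma}

\begin{proof}
Divide $\R^3$ into cubes of side $\lambda/2$, and let $n_\nu$ be the number of particles in the $\nu$-th cube. Two particles in the same cube contribute at least $1/(2\lambda)$ to $N^2\cI$. Hence the number of pairs with $d_{ij}\le2L\lambda$ is at most $C\sum_\nu n_\nu^2\le C(N+\lambda N^2\cI)$. Since $(r+d_{ij})^{-1}\le1/\lambda$ when $d_{ij}>\lambda$, we obtain from \eqref{scales}
\begin{equation}\label{count}
\frac1{N^2}\sum_{i\ne j,\ d_{ij}\le2L\lambda}\frac1{r+d_{ij}}\le C(\cI+\lambda^2).
\end{equation}

We have $\int h_ih_j\le C/r$ by the Cauchy-Schwarz inequality, and also $\int h_ih_j\le\int|x-q_i|^{-2}|x-q_j|^{-2}=C/d_{ij}$. Moreover $\int k_i\varphi_j\le2/(r+d_{ij})$. Both integrals vanish if $d_{ij}>2L\lambda$. Next, either $\ell_i=\lambda$, or $\ell_i=d_{ij}/4$ for some $j\ne i$ with $d_{ij}<4\lambda$. So \eqref{count} and \eqref{scales} bound the first two sums in \eqref{p1}. The third term is bounded by these two, because $\int h_i^*h_i\le C/(r+\ell_i)$. The same facts and the Cauchy-Schwarz inequality give the first estimate in \eqref{p2}.

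For the second, use $k_i\le C\lambda h_i$ in the terms with $i\ne j$. On the diagonal use $\|k_i\|^2\le C\lambda$ and $\int k_ih_i\le C\log(1+L\lambda/r)\le C\log(2+N)$. This gives
\[
\Big\|\frac1N\sum_ik_i\Big\|^2\le C\lambda^2\cQ,\qquad
\frac1{N^2}\sum_{i,j}\int k_ih_j\le C\lambda\cQ+C\frac{\log(2+N)}N .
\]
The last term is at most $C\lambda^2$, and the estimate follows.
\end{proof}

\subsection{Relative energy estimates}

\noindent For $|w|\le\beta$ and $|v|<1$, we have
\[
\gamma(v)(1-w\cdot v)-\sqrt{1-|w|^2}=\frac{\gamma(v)}2\Big[|v-w|^2+\big(\sqrt{1-|v|^2}-\sqrt{1-|w|^2}\big)^2\Big].
\]
The difference of the square roots is at most $2|v-w|/\sqrt{1-\beta^2}$ in size. Therefore
\begin{equation}\label{kin1}
c\cK\le\frac1N\sum_i\Big[m\gamma(v_i)-u_i\cdot p(v_i)-m\sqrt{1-|u_i|^2}\Big]\le C\cK .
\end{equation}
We also have
\begin{equation}\label{kin2}
|v-w|\,|p(v)-p(w)|+|p(v)-p(w)-Dp(w)(v-w)|\le C\gamma(v)|v-w|^2 .
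\end{equation}
For $|v|\le(1+\beta)/2$ this is Taylor's formula. Otherwise $|v-w|\ge(1-\beta)/2$, and the left side is at most $C\gamma(v)$.

\begin{lemma}\label{lemcoer}
If $\lambda_0$ is small, then \eqref{coer} holds.
\end{lemma}

\begin{proof}
{\bf Step 1: Screening.} Let $K_w^\lambda=(K_w-\frac1{16\pi\lambda})_+$, which is supported in $\{|x|_w\le4\lambda\}$. The function $K_w-K_w^\lambda=\min\{K_w,\frac1{16\pi\lambda}\}$ is superharmonic for $\Delta_w$, and harmonic off the ellipsoid $\{|x|_w=4\lambda\}$. Thus $-\Delta_wK^\lambda_w$ is the Dirac mass at $0$ minus a nonnegative measure on this ellipsoid. Put
\[
\psi_i=(K^\lambda_{u_i}*\varphi_r)(\cdot-q_i),\qquad \tilde S_i=\mathcal F_{u_i}\psi_i,\qquad \tilde S=\frac1N\sum_i\tilde S_i .
\]
These functions are smooth and compactly supported, and
\begin{equation}\label{screen}
0\le\psi_i\le Ck_i,\qquad|\nabla\psi_i|+|\tilde S_i|\le Ch_i,\qquad \dv\tilde S_i^E=\varphi_i-\sigma_i .
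\end{equation}
Here $\sigma_i\ge0$ is supported in $\{3\lambda\le|x-q_i|\le L\lambda\}$, and $\int\sigma_i=1$ by the divergence theorem. For $|x-q_i|<3\lambda$ we have
\[
\psi_i=\phi_{u_i}(\cdot-q_i)-\frac1{16\pi\lambda},\qquad \tilde S_i=S_i .
\]
Hence $\tilde G=F'-\tilde S$ satisfies $|\tilde G-G|\le\frac CN\sum_ih_i^*$, and \eqref{p1} gives
\begin{equation}\label{GG}
\|\tilde G-G\|^2\le C(\cI+\lambda^2).
\end{equation}

{\bf Step 2: Expansion of the field energy.} We have
\[
W_{\hat u}(F')=W_{\hat u}(\tilde G)+\Sigma_{\hat u}\tilde S\cdot\big(F'-\tfrac12\tilde S\big).
\]
Let $\theta_i=1-|u_i|^2$. By \eqref{Fw} and Lemma \ref{mult}, $\Sigma_{\hat u}\tilde S_i=(-\theta_i\nabla\psi_i,0)+O(k_i)$. Also $|F'-\frac12\tilde S|\le CM$. We integrate by parts and use \eqref{pert}, \eqref{screen}, \eqref{p2} and $\int\psi_i\rho\le C\lambda^2$. The result is
\begin{equation}\label{expand}
\int W_{\hat u}(F')=\int W_{\hat u}(\tilde G)+\frac1{2N^2}\sum_{i,j}\theta_i\int\psi_i(\varphi_j+\sigma_j)+O(\lambda\cQ+\lambda^2).
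\end{equation}
Since $\psi_i\le C/\lambda$ on the support of $\sigma_i$, formula \eqref{self} shows that the terms with $i=j$ add up to
\[
\frac{\kappa_N}N\sum_ig(u_i)+O\Big(\frac1{N\lambda}\Big).
\]

The terms with $i\ne j$ are nonnegative. Suppose that $d_{ij}\le\lambda$. If $x\in\operatorname{supp}\varphi_j$ and $y\in\operatorname{supp}\varphi_i$, then $|x-y|\le d_{ij}+2r\le3\lambda$. So $K^\lambda_{u_i}(x-y)\ge[16\pi(d_{ij}+2r)]^{-1}$. The terms with $i\ne j$ therefore add up to at least $c\cI$. They add up to at most $C(\cI+\lambda^2)$ by \eqref{p1}, because $\int\psi_i\sigma_j=\int\psi_i\varphi_j+\int\nabla\psi_i\cdot\tilde S_j^E$.

Inserting these facts and \eqref{kin1} into \eqref{H}, we obtain
\[
c\big(\cK+\|\tilde G\|^2+\cI\big)-C(\lambda\cQ+\lambda^2)\le\cH\le C\big(\cQ+\|\tilde G\|^2\big).
\]
By \eqref{GG}, this gives \eqref{coer} for small $\lambda$.
\end{proof}

To differentiate $\cH$, it is convenient to remove the self-fields only on the disjoint balls $\Omega_i$. Put
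\[
R=F'-\frac1N\sum_i\mathbf 1_{\Omega_i}S_i .
\]
Then $F'=\frac1NS_i+R$ on $\Omega_i$, and $F'=R$ outside $\bigcup_i\Omega_i$. Since $|R-G|\le\frac CN\sum_ih_i^*$ and $\|h_i\|^2\le C/r$, we deduce from \eqref{p1} and \eqref{scales} that
\begin{equation}\label{R}
\|R\|^2\le C\cQ,\qquad
\frac1N\sum_i|\delta_i|\int_{\Omega_i}h_i|R|\le\frac C{\sqrt{Nr}}\,\cK^{1/2}\|R\|\le C\cQ .
\end{equation}
For $b\in\R^3$ define $Z_{w,b}=(S_w^B\times b,\ b\times S_w^E)$, so that
\begin{equation}\label{Z}
Z_{w,b}\cdot X=b\cdot\big(X^E\times S_w^B+S_w^E\times X^B\big).
\end{equation}
Let $Z_i=Z_{u_i,a_i}(\cdot-q_i)$ and
\begin{equation}\label{lin}
\mathcal L=\frac1N\sum_i\Big[\kappa_N\nabla^2g(u_i)a_i\cdot\delta_i+\int_{\Omega_i}Z_i\cdot R\Big].
\end{equation}

\begin{lemma}\label{lemH}
The function $\cH$ is Lipschitz, and for a.e. $t$,
\[
\frac{d\cH}{dt}=-\mathcal L+O\big(\cQ+|\kappa_N-\kappa|^2\big).
\]
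\end{lemma}

\begin{proof}
{\bf Step 1: The energy identity.} Let $\mathbb T=E'\otimes E'+B'\otimes B'-\frac12|F'|^2I$. Smooth solutions of \eqref{pert} obey
\[
\partial_t\tfrac12|F'|^2+\dv(E'\times B')=-J'\cdot E',\qquad
\partial_t(E'\times B')-\dv\mathbb T=-\rho'E'-J'\times B' .
\]
Subtract $\hat u$ times the second law from the first, and integrate:
\begin{equation}\label{poynting}
\frac d{dt}\int W_{\hat u}(F')=\int(E'+\hat u\times B')\cdot(\rho'\hat u-J')
+\int\big[\mathbb T:\nabla\hat u-\partial_t\hat u\cdot(E'\times B')\big].
\end{equation}
Our fields are only in $C([0,T];L^2)$, with $\rho',J'\in L^\infty(0,T;L^2)$. However, \eqref{pert} commutes with mollification in $x$, and \eqref{poynting} contains no derivative of $F'$, $\rho'$ or $J'$. So its time-integrated form passes to the limit.

The derivative of the $i$-th bracket in \eqref{H} is
\[
\delta_i\cdot\frac d{dt}p(v_i)-\dot u_i\cdot\big(p(v_i)-p(u_i)\big)-\kappa_N\nabla g(u_i)\cdot\dot u_i .
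\]
In \eqref{poynting} we have $\rho'\hat u-J'=\frac1N\sum_i\varphi_i(\hat u-v_i)+\rho(u-\hat u)$, and
\[
(E'+\hat u\times B')\cdot(\hat u-v_i)=(E'+v_i\times B')\cdot\big((\hat u-u_i)-\delta_i\big).
\]
By \eqref{micro}, the part with $\delta_i$ cancels the contribution of $F'$ to $\delta_i\cdot\frac d{dt}p(v_i)$. We are left with $\frac{d\cH}{dt}=I_1+I_2+I_3$, where
\begin{align*}
I_1&=\frac1N\sum_i\Big[\delta_i\cdot\int\varphi_i(E+v_i\times B)-\dot u_i\cdot\big(p(v_i)-p(u_i)\big)\Big],\\
I_2&=\frac1N\sum_i\int\varphi_i(\hat u-u_i)\cdot(E'+v_i\times B')+\int\rho\,(u-\hat u)\cdot(E'+\hat u\times B'),\\
I_3&=\int\big[\mathbb T:\nabla\hat u-\partial_t\hat u\cdot(E'\times B')\big]-\frac{\kappa_N}N\sum_i\nabla g(u_i)\cdot\dot u_i .
\end{align*}

{\bf Step 2: Estimates of the three terms.} Since $\delta_i\cdot(v_i\times B)=\delta_i\cdot(u_i\times B)$, the momentum equation in \eqref{macro} gives
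\[
\delta_i\cdot\int\varphi_i(E+v_i\times B)=\delta_i\cdot DP_\kappa(u_i)a_i+O(r|\delta_i|).
\]
By \eqref{udot} and \eqref{kin2},
\[
\dot u_i\cdot\big(p(v_i)-p(u_i)\big)=a_i\cdot Dp(u_i)\delta_i+O\big(\gamma(v_i)|\delta_i|^2\big).
\]
The matrix $Dp$ is symmetric and $DP_\kappa=Dp-\kappa\nabla^2g$. Hence
\[
I_1=-\frac{\kappa_N}N\sum_i\nabla^2g(u_i)a_i\cdot\delta_i+O\big(\cQ+|\kappa_N-\kappa|^2\big).
\]

Lemma \ref{mult} implies $\varphi_i|\hat u-u_i|\le Ch_i^*$. Using \eqref{p2}, $\rho\in L^2\cap L^\infty$ and $\int h_j\le C\lambda$, we find
\[
|I_2|\le C\cQ+C\lambda\int\rho M\le C\cQ+C\lambda(\|G\|+\lambda)\le C\cQ .
\]

In $I_3$, the integrand is $O(|R|^2)$ outside $\bigcup_i\Omega_i$. On $\Omega_i$ we have $\nabla\hat u=0$ and $\partial_t\hat u=\dot u_i$. By \eqref{self} and Lemma \ref{soliton},
\[
\frac1{N^2}\int_{\Omega_i}S_i^E\times S_i^B=-\frac{\kappa_N}N\nabla g(u_i)+O\Big(\frac1{N^2(r+\ell_i)}\Big).
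\]
So the part of $E'\times B'$ that is quadratic in $S_i$ cancels the last sum in $I_3$, with an error $O(\cQ)$ by \eqref{p1}. The part quadratic in $R$ is $O(\cQ)$. In the mixed part we may replace $\dot u_i$ by $a_i$, by \eqref{udot} and \eqref{R}. In view of \eqref{Z},
\[
I_3=-\frac1N\sum_i\int_{\Omega_i}Z_i\cdot R+O(\cQ).
\]
Adding the three estimates proves the lemma.
\end{proof}

\subsection{Estimates of the corrector}

\noindent For $\kappa>0$, a direct estimate gives only $|\mathcal L|\le C\cQ^{1/2}$, which is too weak for Gronwall's inequality. We remove $\mathcal L$ by testing \eqref{pert} with the field constructed in the next lemma. Write $\partial_b=b\cdot\nabla_w$ for the derivative with respect to the velocity parameter.

\begin{lemma}\label{lemY}
There are an $\R^6$-valued function $Y=Y_{w,b}$ and scalar functions $\Psi=\Psi_{w,b}$, $\Xi=\Xi_{w,b}$, all of order $1$ and linear in $b$, such that
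\begin{equation}\label{Y1}
-(w\cdot\nabla+\cA)Y=Z_{w,b}-(\nabla\Psi,\nabla\Xi).
\end{equation}
Moreover, for every $\delta\in\R^3$,
\begin{equation}\label{Y2}
\int\big(Z_{w,b}-\delta\cdot\nabla Y\big)\cdot S_w+\int\varphi_r\big(\Psi-(w+\delta)\cdot Y^E\big)=\frac{e_0}r\,\nabla^2g(w)b\cdot\delta .
\end{equation}
\end{lemma}

\begin{proof}
The divergences of $S_w^E$ and $S_w^B$ do not depend on $w$. So both components of $\partial_bS_w$ are divergence free. Define
\[
Y=\cA(-\Delta)^{-1}\partial_bS_w,\qquad \Psi=\partial_b\Phi_w+w\cdot Y^E,\qquad \Xi=w\cdot Y^B .
\]
Since $\cA^2=\Delta$ on divergence-free fields, $\cA Y=-\partial_bS_w$.

The Fourier transform of $Y$ is $\widehat{\varphi_r}$ times a multiplier that is homogeneous of degree $-2$ in $\xi$ and smooth on $\{\xi\ne0,\ |w|<1\}$. The inverse transform of this multiplier is homogeneous of degree $-1$. It is smooth on $\{x\ne0,\ |w|<1\}$, as one sees by splitting the multiplier into an integrable part with compact support and a symbol. Thus $Y$, $\Psi$ and $\Xi$ are of order $1$.

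The formula $w\times\curl V=\nabla(w\cdot V)-w\cdot\nabla V$ yields
\[
(w\cdot\nabla+\cA)Y=\Sigma_w\cA Y+\big(\nabla(w\cdot Y^E),\nabla(w\cdot Y^B)\big).
\]
Applying $\partial_b$ to $\Sigma_wS_w=(-\nabla\Phi_w,0)$ yields $\Sigma_w\partial_bS_w=Z_{w,b}-(\nabla\partial_b\Phi_w,0)$. These two identities give \eqref{Y1}.

By \eqref{Z} and \eqref{self},
\[
\int Z_{w,b}\cdot S_w=-\frac{2e_0}r\partial_bg=-\int\varphi_r\,\partial_b\Phi_w .
\]
Hence the left side of \eqref{Y2} equals
\[
-\int(\delta\cdot\nabla Y)\cdot S_w-\int\varphi_r\,\delta\cdot Y^E
=\int Y\cdot\big(\delta\cdot\nabla S_w-(\delta\varphi_r,0)\big).
\]
Applying $\partial_\delta$ to \eqref{travel}, we see that the last bracket is $-(w\cdot\nabla+\cA)\partial_\delta S_w$. We integrate by parts and use \eqref{Y1}. The gradients drop out because $\partial_\delta S_w$ is divergence free, and we obtain
\[
-\int Z_{w,b}\cdot\partial_\delta S_w=-\,b\cdot\partial_\delta\int S_w^E\times S_w^B=\frac{e_0}r\nabla^2g(w)b\cdot\delta .
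\]
In each integration by parts the boundary integrand is $O(|x|^{-3})$, so there is no contribution from infinity.
\end{proof}

Let $Y_i,\Psi_i,\Xi_i$ be these functions for $(w,b)=(u_i,a_i)$, evaluated at $x-q_i$. Let $\zeta_i=\chi((x-q_i)/\lambda)$, which equals $1$ on $\Omega_i$ and on the support of $\varphi_i$. The corrector is
\begin{equation}\label{C}
\cC=\frac1N\sum_i\int\zeta_iY_i\cdot F' .
\end{equation}

\begin{lemma}\label{lemC}
The function $\cC$ is $C^1$ and satisfies \eqref{Csmall}. Moreover, $\frac{d\cC}{dt}=\mathcal L+O(\cQ)$.
\end{lemma}

\begin{proof}
We have $\zeta_i(|Y_i|+|\Psi_i|+|\Xi_i|)\le Ck_i$, so \eqref{Csmall} follows from \eqref{p2}. The field $\zeta_iY_i$ is $C^1$ in $t$, and smooth with compact support in $x$. Thus \eqref{pert} gives
\[
\frac d{dt}\int\zeta_iY_i\cdot F'=\int(\partial_t-\cA)(\zeta_iY_i)\cdot F'-\int\zeta_iY_i^E\cdot J',
\]
and the right side is continuous in $t$.

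A derivative that falls on $\zeta_i$ produces a term $O(\lambda^{-2})$ supported in $\{\lambda\le|x-q_i|\le2\lambda\}$. Such a term is $O(h_i^*)$. A time derivative that falls on the parameters $u_i,a_i$ produces $O(k_i)$, by \eqref{udot}. Since $\dot q_i=u_i+\delta_i$, identity \eqref{Y1} implies
\[
(\partial_t-\cA)(\zeta_iY_i)=\zeta_i(Z_i-\delta_i\cdot\nabla Y_i)-\big(\nabla(\zeta_i\Psi_i),\nabla(\zeta_i\Xi_i)\big)+O(h_i^*+k_i).
\]
Outside $\Omega_i$, the first term on the right is also $O(h_i^*)$. The divergence constraints in \eqref{pert} and the bounds \eqref{p2} now give
\begin{equation}\label{Cdot}
\frac{d\cC}{dt}=\frac1N\sum_i\Big[\int_{\Omega_i}(Z_i-\delta_i\cdot\nabla Y_i)\cdot\Big(\frac{S_i}N+R\Big)
+\int\zeta_i\big(\Psi_i\rho'-Y_i^E\cdot J'\big)\Big]+O(\cQ).
\end{equation}

We make three simplifications, each with total error $O(\cQ)$. The term $(\delta_i\cdot\nabla Y_i)\cdot R$ can be dropped by \eqref{R}, because $|\nabla Y_i|\le Ch_i$ on $\Omega_i$. The integral that contains $S_i$ can be extended to $\R^3$, because this changes the $i$-th bracket by $O(N^{-1}(r+\ell_i)^{-1})$ and \eqref{p1} applies. In the last integral we can keep only the $i$-th particle. Indeed, the other particles and the fluid contribute at most $\frac CN\sum_{j\ne i}\int k_i\varphi_j+C\lambda^2$, and \eqref{p1} applies again.

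The $i$-th bracket has become
\[
\int_{\Omega_i}Z_i\cdot R+\frac1N\Big[\int(Z_i-\delta_i\cdot\nabla Y_i)\cdot S_i+\int\varphi_i\big(\Psi_i-v_i\cdot Y_i^E\big)\Big].
\]
By \eqref{Y2}, this is the $i$-th bracket of \eqref{lin}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Lemma \ref{lemcoer} gives \eqref{coer}, and Lemma \ref{lemC} gives \eqref{Csmall}. When the formulas of Lemmas \ref{lemH} and \ref{lemC} are added, $\mathcal L$ cancels and \eqref{gron} remains.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm2}]
By \eqref{coer} and \eqref{Csmall}, we can choose $C_0$ large and $\lambda_0$ small so that $y=\cH+\cC+C_0\lambda^2$ satisfies $c\cQ\le y\le C\cQ$. Then \eqref{gron} reads $\dot y\le Cy+C|\kappa_N-\kappa|^2$. Gronwall's inequality gives
\begin{equation}\label{final}
\sup_{[0,T]}\cQ\le C\big(\cQ(0)+|\kappa_N-\kappa|^2\big),
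\end{equation}
which implies \eqref{main}.

The first bound in \eqref{conv} holds because $\|F'-G\|_{L^1}\le C\lambda$. For the second, let $\eta(x)=\Theta(x,u(t,x))$. Then
\[
\Big|\frac1N\sum_i\Theta(q_i,v_i)-\int\eta\rho_N\Big|\le C_\Theta(\cK^{1/2}+r),\qquad
\Big|\int\eta\rho'\Big|=\Big|\int\nabla\eta\cdot E'\Big|\le C_\Theta\|F'\|_{L^1+L^2}.
\]
Both right sides are at most $C_\Theta\epsilon_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Since $g\ge0$, \eqref{H} and \eqref{kin1} give $\cH\le C(\cK+\|F'\|^2)$. By \eqref{coer},
\[
\cQ(0)\le C\big(\cK(0)+\|F'(0)\|^2+\lambda^2\big).
\]
In the other direction, \eqref{p1} and $\|h_i\|^2\le C/r$ give $\|F'\|^2\le C\|M\|^2\le C(\cQ+\frac1{Nr})$. We conclude by \eqref{final}, using $\kappa_N^2\le\kappa_N$ and $\lambda^2\le r^2+\frac1{Nr}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
All quantities are taken at $t=0$. The two components of $\mathbb ES_1$ have divergences $\varphi_r*\rho$ and $0$. So $F^{\rm in}$ is divergence free, and $F_N$ satisfies the constraints.

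Split $S_i=S_i^<+S_i^>$ according to whether $|x-q_i|<\lambda$ or not. Then
\[
G=(\varphi_r*F-F)+\frac1N\sum_i\big(S_i^>-\mathbb ES_i^>\big)-\mathbb ES_1^< .
\]
The first term has norm at most $r\|\nabla F\|$. The second is an average of independent centred fields, so its mean square norm is at most $N^{-1}\mathbb E\|S_1^>\|^2\le C/(N\lambda)$. The third is bounded pointwise by $C\rho*(|x|^{-2}\mathbf 1_{\{|x|<\lambda\}})$, so its norm is at most $C\lambda$. Finally, $\cK=0$ and
\[
\mathbb E\,\cI\le\|\rho\|_{L^\infty}\int_{|x|\le\lambda}\frac{dx}{|x|}\le C\lambda^2 .
\]
Hence $\mathbb E\,\cD(0)\le C\lambda^2\le C(N^{-2/3}+r^2)$.
\end{proof}

\section{Appendix: The moving charge and solvability of the models}

\noindent Formulas \eqref{travel} and \eqref{self} are classical, and so is the global solvability of the Abraham model; see \cite{Ab,BD,Sp}. We include short proofs.

\begin{proof}[Proof of Lemma \ref{soliton}]
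Consider $H_w*\varphi_r$. If $|x|\ge2r$, then $|x-y|\ge|x|/2$ on the support of $\varphi_r(y)$. If $|x|\le2r$, the convolution is at most $Cr^{-3}\int_{|y|\le3r}|y|^{-k}dy$. This proves the pointwise bound.

We have $S_w^B=w\times S_w^E$, and $S_w^E+w\times S_w^B$ is a gradient by \eqref{Fw}. Take the curl of both relations and use $\curl(w\times V)=w\dv V-w\cdot\nabla V$. This gives the two components of \eqref{travel}.

The Fourier transform of $\phi_w$ is $\widehat{\varphi_r}/(|\xi|^2-(w\cdot\xi)^2)$, and $\widehat{\varphi_r}$ is radial. The mean of $(1-(w\cdot\omega)^2)^{-1}$ over the unit sphere is $\operatorname{artanh}|w|/|w|$. Since $\frac12\int\phi_0\varphi_r=e_0/r$, Plancherel's theorem gives the first formula in \eqref{self}. By \eqref{Fw}, that formula can be written as $\int W_w(S_w)=\frac{e_0}rg(w)$. Applying $\partial_b$, we find
\[
\frac{e_0}r\partial_bg=-\int\nabla\Phi_w\cdot\partial_bS_w^E-b\cdot\int S_w^E\times S_w^B .
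\]
The first integral vanishes because $\dv\partial_bS_w^E=0$. This proves the second formula.
\end{proof}

\begin{proof}[Proof of Lemma \ref{exist}]
(i) Take $(q_i,p(v_i))_{i\le N}\in\R^{6N}$ and $F_N\in L^2$ as unknowns. Then \eqref{micro} is a locally Lipschitz perturbation of the unitary group generated by $\cA$, so it has a unique local solution. The energy $\frac mN\sum_i\gamma(v_i)+\frac12\|F_N\|^2$ is conserved and $|\dot q_i|<1$. Hence the solution is global. The constraints persist because $\partial_t\rho_N+\dv J_N=0$.

(ii) Consider the system
\begin{equation}\label{sym}
\left\{
\begin{aligned}
&\partial_tu+u\cdot\nabla u=DP_\kappa(u)^{-1}(E+u\times B),\\
&\partial_tE+u\dv E-\curl B=0,\qquad \partial_tB+u\dv B+\curl E=0 .
\end{aligned}\right.
\end{equation}
Write its second line as $\partial_tF+\sum_kA_k(u)\partial_kF=0$. For constant $w$ and any smooth $F$, expanding the products gives
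\[
\sum_kF\cdot\Sigma_wA_k(w)\partial_kF=\dv\Big(E\times B+(w\cdot E)E+(w\cdot B)B-\tfrac12|F|^2w\Big).
\]
The right side has the form $\sum_kF\cdot Q_k\partial_kF$ with symmetric matrices $Q_k$. The values of $F$ and $\nabla F$ at a point are arbitrary, so $\Sigma_wA_k(w)=Q_k$. Thus $\operatorname{diag}(I,\Sigma_u)$ is a positive definite symmetrizer for \eqref{sym} on $\{|u|<1\}$.

We now use the following standard theorem \cite{Ka}, \cite[Chapter 2]{Ma}. Consider a symmetrizable hyperbolic system on $\R^3$ with smooth coefficients and a smooth source that vanishes at the zero state. For $H^3$ data with values in a compact subset of the state space, it has a solution in $C([0,T];H^3)\cap C^1([0,T];H^2)$ for some $T>0$, again with values in a compact subset.

By Sobolev's embedding, this solution of \eqref{sym} is $C^1$ and bounded together with its first derivatives. Both $\rho=\dv E$ and $\dv B$ solve the continuity equation with the Lipschitz velocity $u$. Hence $\rho(t)$ is a probability density and $\dv B=0$, and we have a regular solution of \eqref{macro}.
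\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Ab} M. Abraham, Prinzipien der Dynamik des Elektrons, Ann. Phys. 10 (1903).
\bibitem{BG} D. Bambusi, L. Galgani, Some rigorous results on the Pauli-Fierz model of classical electrodynamics, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 58 (1993).
\bibitem{BD} G. Bauer, D. D\"urr, The Maxwell-Lorentz system of a rigid charge, Ann. Henri Poincar\'e 2 (2001).
\bibitem{BP} I. Ben Porat, From the Maxwell-Schr\"odinger equation to the Euler-Maxwell equation in the semiclassical limit, arXiv:2610.11199.
\bibitem{BMP} Y. Brenier, N. Mauser, M. Puel, Incompressible Euler and e-MHD as scaling limits of the Vlasov-Maxwell system, Commun. Math. Sci. 1 (2003).
\bibitem{EKR} Y. Elskens, M. K.-H. Kiessling, V. Ricci, The Vlasov limit for a system of particles which interact with a wave field, Comm. Math. Phys. 285 (2009).
\bibitem{Go} F. Golse, The mean-field limit for a regularized Vlasov-Maxwell dynamics, Comm. Math. Phys. 310 (2012).
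\bibitem{IKM} V. Imaikin, A. Komech, N. Mauser, Soliton-type asymptotics for the coupled Maxwell-Lorentz equations, Ann. Henri Poincar\'e 5 (2004).
\bibitem{Je} R. L. Jerrard, Vortex dynamics for the Ginzburg-Landau wave equation, Calc. Var. Partial Differential Equations 9 (1999).
\bibitem{Ka} T. Kato, The Cauchy problem for quasi-linear symmetric hyperbolic systems, Arch. Ration. Mech. Anal. 58 (1975).
\bibitem{KS1} M. Kunze, H. Spohn, Adiabatic limit for the Maxwell-Lorentz equations, Ann. Henri Poincar\'e 1 (2000).
\bibitem{KS2} M. Kunze, H. Spohn, Slow motion of charges interacting through the Maxwell field, Comm. Math. Phys. 212 (2000).
\bibitem{La} D. Lazarovici, A particle approximation for the relativistic Vlasov-Maxwell dynamics, arXiv preprint (2016).
\bibitem{LP} D. Lazarovici, P. Pickl, A mean field limit for the Vlasov-Poisson system, Arch. Ration. Mech. Anal. 225 (2017).
\bibitem{Ma} A. Majda, Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables, Springer, 1984.
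\bibitem{PS} M. Puel, L. Saint-Raymond, Quasineutral limit for the relativistic Vlasov-Maxwell system, Asymptot. Anal. 40 (2004).
\bibitem{Sa} T. Salvi, Semi-classical limit of the massive Klein-Gordon-Maxwell system toward the relativistic Euler-Maxwell system via an adapted modulated energy method, arXiv preprint (2025).
\bibitem{Se} S. Serfaty, Mean field limit for Coulomb-type flows, with an appendix by M. Duerinckx and S. Serfaty, Duke Math. J. 169 (2020).
\bibitem{Sp} H. Spohn, Dynamics of Charged Particles and Their Radiation Field, Cambridge University Press, 2004.
\bibitem{YZ} H. Yao, C. Zhu, Large-time behavior of solutions to the outflow problem for the compressible Navier-Stokes-Maxwell equations, arXiv:2108.02619.
\end{thebibliography}

\end{document}
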